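# Neutral cycles are the only source of Lipschitz phase transitions for smooth interval maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the phase diagram, on the space of Lipschitz potentials, of every topologically exact smooth interval map with non-flat critical points. Nothing is assumed about the critical orbits. There is one chaotic phase, one convex stationary phase for each neutral cycle, and no other phase. In particular, if there is no neutral cycle, every Lipschitz potential has a unique equilibrium state, which is exponentially mixing, and the pressure is analytic. For small Hölder exponents this fails: Fibonacci maps of critical order greater than 2 freeze on their post-critical Cantor set. This solves a problem of Li and Rivera-Letelier. We also answer a question of Coronel and Rivera-Letelier.

## 1. Introduction

Throughout, X is a compact interval and f: X → X satisfies two assumptions.

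- It is *topologically exact*: every nondegenerate interval has an iterate equal to X.
- It is *C³ with non-flat critical points*: it has finitely many critical points, it is C³ away from them, and near each of them it satisfies |f(x)| = |x|^ℓ, with ℓ > 1, in suitable C³ charts.

For continuous φ, the pressure is P(φ) = sup{h(ν) + ∫φ dν}, taken over invariant probability measures. A measure attaining the supremum is an *equilibrium state*. The potential φ is *hyperbolic* if P(φ) > max_ν ∫φ dν.

We say that P is *analytic at φ* in a given space of potentials if t ↦ P(φ+tψ) is real-analytic near 0 for every ψ in that space. Otherwise there is a *phase transition* at φ. A cycle of period n is *neutral* if |Dfⁿ| = 1 on it.

### Previous results

The theory of hyperbolic potentials goes back to Hofbauer and Keller [HK]; see also [BT] and the recent [KLi]. We use the following form.

**Theorem** (Li, Rivera-Letelier [LR2]). *A hyperbolic Hölder potential φ has a unique equilibrium state. This measure has positive entropy and is exponentially mixing, and P is analytic at φ in every Hölder direction.*

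The difficulty is to decide which potentials are hyperbolic. Buzzi [Bu] treated potentials that are Hölder for a symbolic metric. H. Li [HLi] showed that the only obstruction is an equilibrium state with zero Lyapunov exponent.

The strongest general result I know is that of Li and Rivera-Letelier [LR1]. All Hölder potentials are hyperbolic if all cycles are hyperbolic repelling and |Dfⁿ(v)| → ∞ for every critical value v. More generally, if pull-backs of small intervals shrink at a rate n^{−β} with β > 1, then Hölder potentials of exponent greater than 1/β are hyperbolic. They asked what kinds of phase transition can occur for a general smooth one-dimensional map. They also posed the problem of proving that Fibonacci maps of large critical order have one.

Coronel and Rivera-Letelier [CR] obtained the first complete nontrivial phase diagram, for the Pomeau–Manneville map. Intermittent maps with several neutral fixed points are studied in [CM].

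### New results

**Theorem A.** *Let φ be absolutely continuous, and let μ be an ergodic measure with ∫φ dμ = P(φ). Then μ is supported on a cycle. If φ is also Hölder, for instance if it is Lipschitz, then this cycle is neutral.*

Neutral cycles have bounded period [MMS]. By exactness, each iterate of f has finitely many fixed points. So there are finitely many neutral cycles O₁, …, O_p, with p ≥ 0. Let μ_i be the invariant probability measure on O_i. Let H be the set of hyperbolic Lipschitz potentials, and put

F_i = {φ ∈ Lip(X) : P(φ) = ∫φ dμ_i}.

**Theorem B** (the phase diagram).

1. *The complement of H in Lip(X) is F₁ ∪ … ∪ F_p. The set H is open and star-shaped about 0. Each φ ∈ H has a unique equilibrium state, which has positive entropy and is exponentially mixing.*
2. *Each F_i is closed and convex, with nonempty interior. In its interior, μ_i is the only equilibrium state. Its boundary is the graph of a convex Lipschitz function over a closed hyperplane.*
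3. *P fails to be analytic exactly on ∂F₁ ∪ … ∪ ∂F_p.*
4. *(Gibbs phase rule.) For each nonempty A ⊂ {1,…,p}, the set ⋂_{i∈A} F_i lies in a closed subspace of codimension #A − 1 and has nonempty interior in it.*
5. *For each Lipschitz φ there is β\* ∈ (0,∞] such that β ↦ P(βφ) is analytic on (0,β\*) and equals β max_i ∫φ dμ_i for β ≥ β\*.*

Thus **f has a Lipschitz phase transition if and only if it has a neutral cycle**. In particular, the Sinai–Ruelle–Bowen picture holds for all Lipschitz potentials on the core of every non-renormalizable real quadratic map. It also holds for the maps with wild attractors of [BKNS].

Some regularity beyond Hölder continuity is necessary. Let f_ℓ(x) = |x|^ℓ + c(ℓ) be the Fibonacci map of order ℓ, and let Z be the ω-limit set of its critical point. This map has no neutral cycle.

**Theorem C.** *For every ℓ > 2 and every sufficiently small γ > 0, the map f_ℓ satisfies P(−C dist(·,Z)^γ) = 0 for all large C.*

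Since P(0) > 0, this is a phase transition. The problem in [LR1, §1.1] asks for this statement for large ℓ.

Finally, we answer the question posed in [CR, §1.3].

**Theorem D.** *For the Pomeau–Manneville map with parameter α ∈ (0,1], the phase transition locus in C^α is not a codimension-one real-analytic subset.*

### Idea of the proof of Theorem A

We change the metric on X so that f expands by at most about e^{P(φ)−φ}. If ∫φ dμ = P(φ), then μ has almost zero exponent in this metric. The distortion along a tower of intervals is bounded by the variation of φ on the tower. In §2 we show that deep towers have small Lebesgue measure, so this distortion is small, however slowly pull-backs shrink.

If μ has no atoms, we then find almost isometric close returns of large period. In §4 we combine them to produce a short interval all of whose points return to it. This contradicts exactness.

### Conventions

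We write |A| for Lebesgue measure, S_nφ for Birkhoff sums, and osc(φ,T) for sup_T φ − inf_T φ. If f^k(y) lies in an interval T, the *pull-backs of T along the orbit of y* are the components T_j of f^{−(k−j)}(T) containing f^j(y), for 0 ≤ j ≤ k.

Exactness has three consequences.

- **(E1)** For every ε > 0 there is N such that f^N(T) = X for all intervals T with |T| ≥ ε.
- **(E2)** Pull-backs of short intervals are uniformly short.
- **(E3)** No sufficiently short nondegenerate interval has the property that all its points return to it.

(E1) follows by compactness. If (E2) failed, some fixed interval would have arbitrarily short iterates. For (E3), suppose all points of T return to T. Then they return infinitely often, and exactness implies that every orbit meets T. But a short interval cannot meet both of two given distinct cycles.

## 2. Deep towers are thin

### 2.1. Invariant sets on which f is injective

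The next proposition is related to the absence of strongly wandering sets of positive measure [BL, BJ].

**Proposition 1.** *If E is measurable, f(E) ⊂ E, and f is injective on E, then |E| = 0.*

An open interval I is *nice* if fⁿ(∂I) ∩ I = ∅ for all n ≥ 1. Its *return domains* are the components of the set of points of I that return to I. An interval J ⊂ I is *δ-well inside* I if both components of I∖J have length at least δ|J|.

We use the following known results. The first is due to Mañé [Mn]; see also [L1, Theorem 2]. The others are due to van Strien and Vargas [SV, Theorems A, A′, C(1) and Proposition 2], and allow inflection points.

- **(R0)** For almost every y ∈ X, the set ω(y) contains a critical point.
- **(R1)** If c is a recurrent critical point, there are δ > 0 and arbitrarily small nice intervals I ∋ c whose return domain containing c is δ-well inside I.
- **(R2)** Let V and I be nice, with V δ-well inside I. If y ∈ I and f^k(y) ∈ V with k ≥ 1, then the component of f^{−k}(V) containing y is δ′(δ)-well inside the return domain of I containing y.
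- **(R3)** Let fⁿ be a diffeomorphism on T, and let J ⊂ T have fⁿ(J) δ-well inside fⁿ(T). Suppose that J, …, f^{n−1}(J) are disjoint, and that the intervals f^i(T) are short enough in terms of δ. Then fⁿ has distortion at most K(δ) on J, and J is δ′(δ)-well inside T.

As usual, we apply these after extending f to a boundary-preserving map of a larger interval. In this subsection, pull-backs refer to the extension. Property (E2) remains true for pull-backs of subintervals of X, with the same proof.

*Proof of Proposition 1.* Suppose |E| > 0. By (R0), we may shrink E so that one critical point c belongs to ω(y) for all y ∈ E.

We may take c in the interior of X. Indeed, a critical endpoint is not periodic, so a backward orbit of it in ω(y) leaves ∂X. An interior point mapped to ∂X is critical.

*Step 1: there are arbitrarily small nice intervals around c whose return domains are all uniformly well inside them.*

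By (R2), it suffices to find a small nice I′ and an interval V ∋ c, uniformly well inside I′, whose endpoints never return to I′. If c is recurrent, use (R1). Otherwise, take a nice I′ ∋ c whose closure misses the orbit of f(c). Then c is not in the closure of any return domain. So non-returning points accumulate on c from both sides, and V exists.

Let I run through a sequence of intervals given by this step, shrinking to c. All constants below are uniform along the sequence.

*Step 2: a set with controlled entry branches.*

For each critical point whose orbit meets I, mark the first point of that orbit in I. In particular, c is marked. Take a tiny open interval around each marked point. Let 𝒱 be the union of these intervals and of all return domains of I that meet them.

Then 𝒱 has boundedly many components, and no point of ∂𝒱 returns to I. Each component has bounded hyperbolic length in I, so it is uniformly well inside I.

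Given y ∈ E, let k ≥ 1 be least with f^k(y) ∈ 𝒱, and let V be the component containing f^k(y). Let J_j ⊂ T_j be the pull-backs of V ⊂ I. For j < k, the interval T_j misses ∂𝒱 and ∂I. Hence T_j misses 𝒱 for 0 < j < k, and J₁, …, J_k are disjoint. If y ∈ 𝒱, then T₀ ⊂ 𝒱.

Suppose that T_j contains a critical point c′, with 0 < j < k. Let i ≥ j be least with f^i(y) ∈ I. Then f^{i−j}(c′) is the marked point of c′, and it lies in T_i. This forces i = k, so c′ determines j. Thus only boundedly many T_j contain a critical point.

Apply non-flatness at these times and at time 0, and apply (R3) in between. We find that each J_j is uniformly well inside T_j, and that

sup_{J₀} |Df^j| ≤ C|J_j|/|J₀|  for j ≤ k. (1)

Suppose now that the density of E in J₀ tends to 1. By (1), so does its density in J_j, as long as J₀, …, J_{j−1} contain no turning point. If some J_j with j < k contains a turning point, it is invariant under the bi-Lipschitz involution exchanging points with the same image. For the first such j, this contradicts injectivity on E. We conclude:

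(∗) *If the density of E in J₀ tends to 1, then f^k: J₀ → V is a homeomorphism, and the density of f^k(E∩J₀) in V tends to 1.*

*Step 3: counting.*

Pass to a subsequence along which the number of components of 𝒱 is constant and the density of E in each converges. Call a component *good* if the limit is 1. Applying (∗) to a density point of E shows that good components exist.

Let V be good. The intervals J₀ associated with points of E∩V are equal or disjoint. They cover E∩V, and each is uniformly well inside V. So the density of E tends to 1 in at least two of them. By (∗), each of these two maps onto a good component.

By the pigeonhole principle, two distinct such intervals in 𝒱 map onto the same component. By (∗), there are distinct y, y′ ∈ E∩𝒱, with first return times k ≥ k′ to 𝒱, such that f^k(y) = f^{k′}(y′). Injectivity gives f^{k−k′}(y) = y′. Hence k = k′ and y = y′, a contradiction. ∎

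**Corollary 2.** *Let w ≥ 0 be bounded and measurable, with Σ_{f(y)=z} w(y) ≤ w(z) for almost every z. Then w = 0 almost everywhere.*

*Proof.* Suppose a = ess sup w > 0. Let N be the null set where the inequality fails or w > a. The set {w > a/2} ∖ ⋃_{n≥0} f^{−n}(N) has positive measure and is forward invariant, and f is injective on it. This contradicts Proposition 1. ∎

### 2.2. The tower lemma

**Lemma 3.** *Let φ be absolutely continuous. There is a nondecreasing function ε, with ε(t) → 0 as t → 0, having the following property.*

*Let B be an interval and (Ω,ν) a finite measure space. To each point of Ω assign, measurably, an integer k ≥ 1, intervals W₀, …, W_k, and points y_j ∈ W_j, such that f(W_j) ⊂ W_{j+1} and W_k ⊂ B. Define a measure σ by*

σ(A) = ∫ #{j < k : y_j ∈ A} dν.

*If all the intervals W_j with j < k have σ-measure at most M, then*

∫ Σ_{j<k} osc(φ,W_j) dν ≤ M ε(|B|).

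*Proof.* Put w(y) = M^{−1} ∫ #{j < k : y ∈ W_j} dν. The union of all the intervals W_j, j < k, that contain y is a nested union on each side of y. It therefore has σ-measure at most 2M, and so w ≤ 2.

The quantity to be estimated is at most M∫|φ′|w. It suffices to show that w → 0 weak-\* in L^∞ along every sequence of configurations with |B| → 0.

By (E2), the W_j become uniformly short. If f is not injective on W_j, then f(W_j) lies in a vanishing neighbourhood of the critical values. For z outside this neighbourhood and outside B,

Σ_{f(y)=z} w(y) ≤ M^{−1} ∫ #{1 ≤ j ≤ k : z ∈ W_j} dν ≤ w(z).

The left side is uniformly bounded, and the exceptional set has measure tending to 0. The operator w ↦ Σ_{f(y)=·} w(y) is weak-\* continuous, since it is the adjoint of g ↦ |Df|·g∘f on L¹. So every weak-\* limit satisfies the hypothesis of Corollary 2, and vanishes. ∎

## 3. A metric adapted to the potential

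In §§3–4, φ is absolutely continuous and normalized by P(φ) = 0. Put

Lg(x) = Σ_{f(y)=x} e^{φ(y)} g(y).

By [LR1, §2.2], following Przytycki, limsup n^{−1} log sup Lⁿ1 ≤ P(φ) = 0. As in Patterson's construction, for s ∈ (0,1] we define a probability measure by

m_s(A) = const · Σ_{n≥0} e^{−sn} ∫ Lⁿ1_A dx.

It has full support and no atoms. The metric d(x,y) = m_s([x,y]) therefore identifies X with an interval of length 1. From now on B(x,r) denotes a closed d-ball, while |·| remains Euclidean length.

Dropping the term n = 0 shows that, for every interval T,

m_s(f(T)) ≤ e^{s − inf_T φ} m_s(T). (2)

Together with (E1), this gives a bound independent of s:

m_s(T) ≥ c(ε) > 0 whenever |T| ≥ ε. (3)

Put D_n(x) = exp(ns − S_nφ(x)). Let W_j be the pull-backs of B(fⁿx,ρ) along the orbit of x, and let Δ = Σ_{j<n} osc(φ,W_j). Then

W_j ⊃ B(f^jx, e^{−Δ} ρ D_j(x)/D_n(x)). (4)

Indeed, by (2), f^{n−j} is e^Δ D_n(x)/D_j(x)-Lipschitz on W_j. Each endpoint of W_j that is not in ∂X is mapped to a point at distance ρ from fⁿx.

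**Lemma 4.** *If φ is Hölder and μ is supported on a hyperbolic repelling cycle, then ∫φ dμ < 0.*

*Proof.* Suppose ∫φ dμ = 0, and let q be twice the period. Take fundamental domains T_n with disjoint interiors, converging exponentially to a point of the cycle, with f^q(T_{n+1}) = T_n. Then S_{nq}φ ≥ −C on T_n.

By (2) and (3), m_s(T_n) ≥ c e^{−snq}, with c independent of n and s. For small s this contradicts Σ_n m_s(T_n) ≤ 1. ∎

There are no attracting cycles, by (E3). To prove Theorem A, it remains to exclude non-atomic measures.

## 4. Proof of Theorem A

Suppose that μ is ergodic and non-atomic, and that ∫φ dμ = 0.

We consider sequences of data (s,x,k,R), where s ∈ (0,1], the point x has infinite orbit, k ≥ 1 and R > 0. The index of the sequence is suppressed, and all asymptotic notation refers to it. We write a ∼ b for a/b → 1, and a ≪ b for a/b → 0. Set

x_j = f^j(x),  D_j = D_j(x),  B_j(t) = B(x_j, tD_j),  η = d(x₀,x_k) > 0.

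Call the sequence *almost neutral* if

- **(N1)** Σ_{j<k} osc(φ,B_j(R)) → 0;
- **(N2)** D_k → 1 and η ≪ R;
- **(N3)** max_{j≤k} |B_j(R)| → 0.

Steps 1 and 4 below are variants of the smallest interval argument of one-dimensional dynamics; compare [Ma, MMS].

### Step 1. An almost neutral sequence exists

Let N → ∞ and θ = 1/N. Choose an open interval U, around a non-periodic point of supp μ, such that

μ(U) > 0,  |U| ≤ θ,  ε(|U|) ≤ θ²,  f^j(U) ∩ U = ∅ for 1 ≤ j ≤ N.

Fix a compact interval U′ ⊂ U with μ(U′) > 0, and put u(y) = d(y, X∖U). By (3), u ≥ u₀ > 0 on U′, with u₀ independent of s. Choose r ∈ (0,1) so small that

c₀ := u₀² μ(U′) θr/2 > 16r².

Then take s = θc₀.

Let y maximize u(y)² μ(B(y,θr)), and put J = B(y,θr) and B = B(y,2r). At most 2/(θr) balls of radius θr centred in U′ are needed to cover U′. So the maximum is at least c₀. Hence μ(J) ≥ c₀ and u(y) > 4r.

It follows that B ⊂ U and that u ≥ u(y)/2 on B. By maximality, every ball of radius θr centred in B has μ-measure at most 4μ(J). Therefore

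μ(B) ≤ 12 μ(J)/θ. (5)

For x ∈ J, let k = k(x) be the first return time to J. Let W_j be the pull-backs of B(x_k,r) ⊂ B, and put Δ(x) = Σ_{j<k} osc(φ,W_j).

Apply Lemma 3 with ν = μ|_J and y_j = x_j. Kac's formula gives σ = μ, and invariance gives μ(W_j) ≤ μ(B). Using (5), and then Kac's formula again, we obtain

∫_J Δ dμ ≤ 12θ μ(J),  ∫_J log D_k dμ = s ≤ θ μ(J).

By (E3), W₀ does not contain B(x_k,r). Since d(x,x_k) ≤ 2θr, inclusion (4) forces e^{−Δ}/D_k ≤ 1+2θ. Hence

Y := log D_k + Δ + 2θ ≥ 0.

The mean of Y+Δ on J is at most 27θ. So there is x ∈ J with infinite orbit for which Δ = O(θ) and |log D_k| = O(θ).

Put R = r/2. By (4), B_j(R) ⊂ W_j for j ≤ k. With (E2), this shows that the sequence is almost neutral. Moreover, B_k(R) ⊂ U.

### Step 2. Properties of almost neutral sequences

**Lemma 5.** *Take an almost neutral sequence and fix an integer K. The following hold for all choices of indices i, j ∈ [0,Kk].*

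*(a) If i ≡ j mod k, then D_i ∼ D_j and d(x_i,x_j) = O(ηD_i).*

*(b) We have |B_i(R/2)| → 0. If i ≤ j, then f^{j−i} is (1+o(1))D_j/D_i-Lipschitz on B_i(R/2).*

*(c) Let g_{ij} = fⁿ, where 1 ≤ n ≤ k and n ≡ j−i mod k. Then g_{ij} is (1+o(1))D_j/D_i-Lipschitz on B_i(R/2), and d(g_{ij}(x_i),x_j) = O(ηD_j).*

*(d) If d(x_i,x_j) ≪ R max(D_i,D_j), then D_i ∼ D_j.*

*Proof.* Induction using (2) gives the following observation. If Σ_{i≤l<j} osc(φ,B_l(t)) ≤ Δ, then f^{j−i} is e^Δ D_j/D_i-Lipschitz on B_i(e^{−Δ}t).

In particular, f^k is (1+o(1))-Lipschitz on B₀(R/2). So d(x₀,x_{nk}) = O(η) for n ≤ K, and then d(x_j,x_{j+nk}) = O(ηD_j) for j ≤ k. Thus x_{j+nk} ∈ B_j(R). Now (N1) and (N2) give D_{j+nk} ∼ D_j, which proves (a).

It follows that B_{j+nk}(3R/4) ⊂ B_j(R). The observation and (N3) give (b). Statement (c) follows from (a) and (b), applied with K+1.

If (d) fails, we may assume that D_j/D_i stays below a constant smaller than 1 along a subsequence. By (c), g_{ij} then maps B_i(R/2) into itself. This contradicts (E3). ∎

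### Step 3. Passing to a closest return

Choose 0 ≤ i < j ≤ k minimizing d(x_i,x_j)/max(D_i,D_j). Comparison with the pair (0,k) shows that the minimum is o(R). By Lemma 5(d), D_i ∼ D_j.

By Lemma 5(b), the point x_{k+j−i} = f^{k−i}(x_j) lies in B_k(R) ⊂ U. Since x_k ∈ U, we get j−i > N.

Replace (s,x,k,R) by (s, x_i, j−i, D_iR). The new sequence is almost neutral. In addition, k → ∞ and

d(x_a,x_b) ≥ (η/2) max(D_a,D_b)  for 0 ≤ a < b ≤ k. (6)

We will not use μ again.

### Step 4. Enlarging the radius

We enlarge R until the controlled region contains many points of the orbit. Let M → ∞ be a sequence of integers with M ≤ k^{1/4}, to be specified below.

Let t > 0 be least such that some ball B_b(t), with b ∈ [0,3k], contains at least M of the points x₀, …, x_{3k}. Fix such an index b.

Choose l ∈ [0,k) minimizing D_l. By Lemma 5(a), D_a ≥ D_l/2 for all a ≤ 3k. By minimality of t, an interval of d-length at most tD_l/4 contains fewer than M of the points x₀, …, x_{3k}. This has two consequences.

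- Since X has d-length 1, we have tD_l = O(M/k).
- The ball B′ = B_{l+k}(Mt) contains O(M²) of these points.

The d-length of B′ is O(M²/k) = O(k^{−1/2}). By (3), ε(|B′|) is bounded by a sequence that tends to 0 and does not depend on M. Let M grow so slowly that M²ε(|B′|) → 0.

Let W_l, …, W_{l+k} be the pull-backs of B′ along x_l, …, x_{l+k}. If l ≤ a < l+k and x_a ∈ W_j, then x_{a+l+k−j} ∈ B′, and this index is at most 3k. So each W_j contains O(M²) of the points x_l, …, x_{l+k−1}. Lemma 3, with Ω a single point, gives

Σ_{l≤j<l+k} osc(φ,W_j) → 0.

By (4), W_j ⊃ B_j(Mt/2). Whenever Mt/4 > R, Lemma 5(a) also gives B_j(Mt/4) ⊂ B_{j+k}(Mt/2) for j < l. The W_j are uniformly short by (E2).

Hence the sequence remains almost neutral when R is replaced by max(R, Mt/4). After this replacement, t ≪ R.

### Step 5. Producing a trap

Put η′ = ηD_b and G = B_b(R/4). Call a sequence of points x_a *central* if a = O(k) and d(x_a,x_b) ≪ RD_b.

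Let u and v be central. By Lemma 5(c,d), there is an iterate g_{uv} of f that is (1+o(1))-Lipschitz on G and satisfies

d(g_{uv}(u), v) = O(η′).

It maps central points to central points. By Lemma 5(a), g_{vu}∘g_{uv} moves each central point by O(η′).

**Claim.** *There is no central triple u < v < w, even along a subsequence, for which d(u,v) and d(v,w) are comparable and both ≫ η′.*

To see this, let T = B(v, d(u,w)) and λ = max(d(u,v), d(v,w)). A point of T to the left of v is within λ of u. So g_{uv} maps it to a point whose distance from v is at most

(1+o(1))λ + O(η′) < d(u,w).

Thus g_{uv} maps the left half of T into T. In the same way, g_{wv} maps the right half into T. This contradicts (E3), and proves the claim.

We now construct such a triple. The M points in B_b(t) are central. By (6) and Lemma 5(a,d), an interval of d-length 2√M η′ contains only O(√M) of them. So three of them have mutual distances ≫ η′.

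Name these three points u, v, w, with u, v the closest pair. By the claim, d(u,v) ≪ d(u,w).

Put h = g_{uv}. Both h and g_{vu} are (1+o(1))-Lipschitz, and their composition moves u and v by O(η′). Therefore

d(h(v),v) ∼ d(h(v),h(u)) ∼ d(u,v).

By the claim, h(v) and u lie on the same side of v. Hence h exchanges u and v up to an error o(d(u,v)). It has a fixed point between them. By the Lipschitz bound, this fixed point is their midpoint up to the same error.

Use an isometric coordinate with this fixed point at 0. Extend h as a constant beyond each endpoint of X. For ρ ∈ [d(u,v)/2, |w|], where |w| is now the modulus of the coordinate, consider two conditions:

(i) h(ρ) < −ρ/2 and h(−ρ) > ρ/2;

(ii) h(ρ) > ρ/2 or h(−ρ) < −ρ/2.

They are open and mutually exclusive. We show that one of them always holds. Otherwise, after a reflection if necessary, h(ρ) ≤ ρ/2 and |h(−ρ)| ≤ ρ/2. Since h(0) = 0 and h is 1.1-Lipschitz, it follows that

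h ≤ 0.8ρ on [−ρ,ρ],  h ≥ −0.8ρ on [−ρ,0],  h ≥ −0.88ρ on [0,0.8ρ].

Then h maps [−ρ,0.8ρ] ∩ X into itself, contradicting (E3).

Condition (i) holds at ρ = d(u,v)/2. By connectedness, it holds at ρ = |w|. So h(w) and w lie on opposite sides of 0, and |w|/2 < |h(w)| ≤ 1.1|w|. Since |u| ≪ |w|, the points h(w), u, w form a triple forbidden by the claim.

This contradiction proves Theorem A. ∎

## 5. Proof of Theorem B

If φ is not hyperbolic, some ergodic measure μ satisfies ∫φ dμ = P(φ). By Theorem A, μ is one of the μ_i. So H is the complement of ⋃F_i.

Each F_i is closed and convex, because P is continuous and convex and P(φ) ≥ ∫φ dμ_i. We have 0 ∈ H, since f has positive entropy. Also P(tφ) ≥ tP(φ) for t ∈ (0,1], so H is star-shaped. With the theorem of [LR2], this proves (1) and (5).

For a nonempty A ⊂ {1,…,p}, put ρ_A = dist(·, ⋃_{i∈A} O_i). Let ‖·‖ be the Lipschitz norm. Given a Lipschitz ψ, choose g with ‖g‖ ≤ C‖ψ‖ such that ψ + g∘f − g is constant on each O_i. Then every invariant ν satisfies

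∫ψ dν ≤ max_{i∈A} ∫ψ dμ_i + C‖ψ‖ ∫ρ_A dν. (7)

Apply this to the Lipschitz function max(log|Df|, −K), with K so large that it equals log|Df| on the neutral cycles. Ruelle's inequality [Ru] states that h(ν) ≤ max(0, ∫log|Df| dν) for ergodic ν. We obtain h(ν) ≤ C∫ρ_A dν for every invariant ν. Hence

P(ψ − τρ_A) = max_{i∈A} ∫ψ dμ_i  whenever τ ≥ C(1+‖ψ‖). (8)

The set ⋂_{i∈A} F_i lies in the subspace where the integrals against the μ_i, i ∈ A, coincide. This subspace has codimension #A − 1. By (8), the set contains a relative neighbourhood of −τρ_A for large τ. This proves (4).

Now take A = {i}, write ρ_i for ρ_A, and define

τ_i(φ) = inf{τ : φ − τρ_i ∈ F_i}.

By (8), τ_i < +∞. Testing the pressure on another cycle shows that τ_i > −∞. By (7), if φ ∈ F_i and τ ≥ C‖ψ‖, then φ + ψ − τρ_i ∈ F_i.

Thus τ_i is Lipschitz and convex, F_i = {τ_i ≤ 0}, and τ_i(φ − tρ_i) = τ_i(φ) − t. So ∂F_i = {τ_i = 0} is the graph of τ_i over any closed hyperplane complementary to ρ_i.

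In the interior of F_i, an equilibrium state ν satisfies ∫ψ dν ≤ ∫ψ dμ_i for all small ψ, so ν = μ_i. This proves (2).

Finally, P is analytic on H and linear in the interior of each F_i. If φ ∈ ∂F_i, the function t ↦ P(φ − tρ_i) − ∫φ dμ_i vanishes for t ≥ 0 and is positive for t < 0. It is not analytic at 0. This proves (3). ∎

## 6. Proof of Theorem C

### 6.1. A criterion for freezing

**Proposition 6.** *Let f be an interval map with Lipschitz derivative. Let Z be a nonempty compact forward invariant set on which |Dfⁿ| ≤ An^b for all n ≥ 1, where b ≥ 0. If 0 < γ < 1/(2b+1), there is C such that*

h(ν) ≤ C ∫ dist(x,Z)^γ dν

*for every invariant ν. Consequently P(−C′ dist(·,Z)^γ) = 0 for all C′ ≥ C.*

*Proof.* We may assume A ≥ max(1, sup|Df|). Call the orbit segment of length n starting at x *tame* if |Df^j(f^ix)| ≤ 2Aj^b whenever i ≥ 0, j ≥ 1 and i+j ≤ n. Segments of length 1 are tame, and so are subsegments of tame segments. We first show that, for some c > 0,

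dist(x,Z) ≤ c n^{−2b−1} implies that this segment is tame. (9)

Let z ∈ Z be nearest to x, and put p_i = Df(f^iz) and Λ = An^b. Suppose that numbers q_i satisfy |q_i − p_i| ≤ 1/(2Λn). Then every product of j ≤ n consecutive q_i has modulus at most 2Aj^b. This follows by induction on j from

∏q_i − ∏p_i = Σ_i (∏_{l<i} q_l)(q_i − p_i)(∏_{l>i} p_l).

Let K be a Lipschitz constant for Df, and suppose |x−z| ≤ 1/(4KΛ²n). Apply the product bound successively to the difference quotients of f between f^ix and f^iz. This gives |f^ix − f^iz| ≤ 2Λ|x−z| for i ≤ n. Applying it next to q_i = Df(f^ix) proves (9).

Put β = γ(2b+1) < 1. Cut an orbit segment of length T into consecutive tame segments, each as long as possible. Let their lengths be n₁, …, n_q.

Let y be a point of the i-th segment, with i ≤ q−2. The segment of length n_i + n_{i+1} + 1 starting at y is not tame, since it contains an extension of the (i+1)-th segment. By (9),

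dist(y,Z)^γ ≥ c′(n_i + n_{i+1})^{−β}.

For positive n and n′ we have

n^{1−β} ≤ C n(n+n′)^{−β} + (n′)^{1−β}/2.

Indeed, either the last term alone suffices, or n′ = O(n). Summing over i ≤ q−2 and absorbing the last terms gives

Σ_{i≤q} n_i^{1−β} ≤ C Σ_{j<T} dist(f^jx,Z)^γ + O(T^{1−β}).

On the other hand, log|Df^T(x)| ≤ Σ_i log(2An_i^b) ≤ C Σ_i n_i^{1−β}. Divide by T, and apply Birkhoff's theorem and Ruelle's inequality. The last assertion follows because Z carries an invariant measure. ∎

### 6.2. Fibonacci maps

We recall the structure of f_ℓ; see [LM, L2] for the combinatorics and [Ma] for the distortion bounds. The set Z is a minimal Cantor set.

Let I₀ ⊃ I₁ ⊃ … be the principal nest. These are symmetric nice intervals, and I_{n+1} is the return domain of I_n containing 0. Let g_n be the first return map to I_n. For all n ≥ n₀ the following hold.

- **(F1)** Exactly two return domains of I_n meet Z, namely I_{n+1} and another interval J_{n+1}. Their return times are consecutive Fibonacci numbers, which grow exponentially with n.
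- **(F2)** We have g_n(J_{n+2}) = I_{n+1} and g_n(Z∩J_{n+1}) ⊂ I_{n+1}. Also g_n(I_{n+2}) ⊂ J_{n+1}, and g_{n+1} = g_n² on I_{n+2}.
- **(F3)** The branch g_n: J_{n+1} → I_n is a diffeomorphism of uniformly bounded distortion. On I_{n+1}, the map g_n is |x|^ℓ followed by a diffeomorphism of uniformly bounded distortion.

The recursion in the next proof is of the type used in [LM, KN].

**Lemma 7.** *If ℓ > 2, there are A and b such that |Df_ℓ^m| ≤ Am^b on Z for all m ≥ 1.*

*Proof.* Put λ_n = |I_{n+1}|/|I_n|. By (F3),

|Dg_n| ≤ C/λ_n on I_{n+1},  |g_n(I_{n+2})| ≤ Cλ_{n+1}^ℓ |I_n|.

By (F2), |J_{n+2}| ≥ λ_n|I_{n+1}|/C. So (F3) gives |Dg_{n+1}| ≤ C/λ_n on J_{n+2}.

The interval g_{n+1}(I_{n+2}) contains 0, by (F2) at the next level. It also reaches ∂I_{n+1}. Therefore

|I_{n+1}|/2 ≤ |g_n²(I_{n+2})| ≤ C λ_{n−1}^{−1} λ_{n+1}^ℓ |I_n|.

That is, λ_{n+1}^ℓ ≥ cλ_nλ_{n−1}. Since ℓ > 2, induction gives inf λ_n > 0. So |Dg_n| is uniformly bounded on Z∩I_n.

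Fix z ∈ Z, and let Q_n = {j ∈ [0,m] : f_ℓ^j(z) ∈ I_n}. We have three facts.

- By minimality, the convex hull of Q_{n₀} covers [0,m] except for boundedly many steps.
- By (F2), of any two consecutive elements of Q_n, at least one is in Q_{n+1}. So passing from the convex hull of Q_n to that of Q_{n+1} removes at most two returns to I_n.
- By (F1), Q_n has at most one element once n ≥ C log(m+1).

Hence the orbit segment consists of O(log(m+1)) returns and boundedly many single steps. Each has bounded derivative, and the lemma follows. ∎

Proposition 6 and Lemma 7 prove Theorem C. ∎

*Remark.* The discussion preceding the problem in [LR1] states that |Df_ℓⁿ(v)| → ∞ also for ℓ slightly greater than 2. That range should stop at 2. If S is the return time of I_{n+1} to I_n, then (F3) gives |Df_ℓ^S(v)| ≤ Cλ_n^{−ℓ}, which is bounded for every ℓ > 2.

## 7. Proof of Theorem D

Here f(x) = x(1+x^α) mod 1, with the conventions of [CR]. Let x₁ be the discontinuity, let x_{n+1} be the preimage of x_n in [0,x₁], and put J₀ = (x₁,1]. Then x_n^α ∼ 1/(αn), and x_n^α − x_{n+1}^α is comparable to n^{−2}.

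We use the following results of [CR, §§2, 3.1, 4.3], valid for φ ∈ C^α.

- The phase transition locus is the boundary of the open set 𝓘 = {φ : P(φ) > φ(0)}.
- P(φ) is the exponential growth rate of Σ_{fⁿ(y)=1} e^{S_nφ(y)}.
- S_nφ has uniformly bounded oscillation on the components of f^{−n}(J₀).
- If φ(0) = 0 and Σ_n e^{S_nφ(x_n)} = ∞, then φ ∈ 𝓘.

Define Ψ by Ψ(0) = 0 and

Ψ(x_n^α) = −1/n − 2/(n log n)  for n ≥ 2.

Make it affine between these points and constant on [x₂^α,1]. Then Ψ is Lipschitz, so ψ(x) = Ψ(x^α) belongs to C^α. Moreover, e^{S_nψ(x_n)} is comparable to 1/(n log²n).

Take a Lipschitz function χ ≥ 0 equal to 0 on [0,x₂] and to 1 on [x₁,1]. Put φ_K = ψ − Kχ.

For K ≥ 0, the weights sup e^{S_nφ_K} of the first return branches to J₀ have sum at most Ce^{−K}. The weights of the first entry branches are also summable. So for large K,

Σ_n Σ_{fⁿ(y)=1} e^{S_nφ_K(y)} < ∞.

Thus P(φ_K) = 0 and φ_K ∉ 𝓘. For every ε > 0, however, the series Σ_n exp S_n(φ_K + εx^α)(x_n) diverges, so φ_K + εx^α ∈ 𝓘. Hence φ_K lies on the phase transition locus for all large K.

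For very negative K we have P(φ_K) ≥ φ_K(1) > 0, since 1 is a fixed point. Then φ_K ∈ 𝓘.

So the locus contains a half-line but not the whole line. By the identity principle [CR, §2.1], this is impossible for a closed codimension-one real-analytic subset. ∎
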